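\documentclass{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{example}{Example}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\la}{\lambda}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\reg}{\mathrm{reg}}

\title{The Gelfand-Zeitlin system for loop groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct a Gelfand-Zeitlin completely integrable system on the dual of the affine Lie algebra of $U(n)$. Its action variables are the eigenvalues of a periodic chain of Toeplitz operators. They map every coadjoint orbit of the loop group properly, with connected fibers, onto an infinite-dimensional convex polyhedron defined by cyclic interlacing inequalities. On a dense subset of each orbit we obtain a global system of canonical coordinates.

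Constant loops give back the system of Guillemin-Sternberg, and the case $n=1$ gives back the Birkhoff coordinates of G\'erard-Kappeler for the Benjamin-Ono equation. As an application, we linearize the spin Benjamin-Ono equation and extend its flow to $L^2$, where all trajectories are almost periodic.
\end{abstract}

\section{Introduction}

The eigenvalues of the nested corners of a Hermitian matrix satisfy the interlacing inequalities. Guillemin and Sternberg \cite{GS} showed that they are action variables of a completely integrable system on $\mathfrak u(n)^*$, and that the interlacing inequalities describe their range. As a result, a dense subset of each coadjoint orbit is the product of an open polytope and a torus.

In this paper, we obtain the same picture for the loop group of $U(n)$. Let $\LL$ be the space of square integrable functions on the circle with values in Hermitian $n\times n$ matrices, equipped with the affine Lie-Poisson bracket. To $U\in\LL$ we attach the operator
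$$
L=D+U,\qquad D=-i\partial_x,
$$
on $L^2(S^1,\CC^n)$. Let $\epsilon_0,\dots,\epsilon_{n-1}$ be the standard basis of $\CC^n$. In the basis
$$
e_{pn+j}=e^{ipx}\epsilon_j,\qquad p\in\Z,\quad 0\le j<n,
$$
$L$ is a Hermitian matrix infinite in both directions. It has no finite corners, and we use the infinite ones: $L_m$ is the compression of $L$ to the span of $e_m,e_{m+1},\dots$. The spectrum of $L_m$ is a sequence $\la^{(m)}_0\le\la^{(m)}_1\le\dots$, and
\begin{equation}\label{eq:gz}
\la^{(m)}_k\le\la^{(m+1)}_k\le\la^{(m)}_{k+1},\qquad \la^{(m+n)}_k=\la^{(m)}_k+1 .
\end{equation}
The gaps in these inequalities,
$$
a^{(m)}_k=\la^{(m+1)}_k-\la^{(m)}_k,\qquad b^{(m)}_k=\la^{(m)}_{k+1}-\la^{(m+1)}_k,
$$
depend only on $m$ modulo $n$. We define the \emph{affine Gelfand-Zeitlin cone} $\C$ as the set of arrays $\la=(\la^{(m)}_k)_{m\in\Z,\,k\ge0}$ which satisfy \eqref{eq:gz} and
$$
\sum_{m=0}^{n-1}\sum_{k\ge0}(k+1)\,b^{(m)}_k<\infty .
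$$
(It is the slice at level one of a convex cone.) The role of the top row of a finite pattern is played by the limits
$$
d_j=\lim_{k\to\infty}\la^{(j-k)}_k,\qquad d_j\le d_{j+1},\quad d_{j+n}=d_j+1 .
$$
Put $d=(d_0,\dots,d_{n-1})$, and call $d$ \emph{regular} if $d_j<d_{j+1}$ for all $j$. Let $\C_d\subset\C$ be the convex polyhedron of arrays with given $d$. Finally, let $h$ be the Hilbert space of complex sequences $\zeta=(\zeta^{(m)}_k)_{m\in\Z/n,\,k\ge0}$ with $\sum(k+1)|\zeta^{(m)}_k|^2<\infty$. An array is determined by $(d,b)$, and $\C$ carries the topology of the norm $|d|+\sum(k+1)|b^{(m)}_k|$.

Our main result is as follows.

\begin{thm}\label{thm:main}
Let $\Lambda(U)$ be the array of eigenvalues of the operators $L_m$.
\begin{enumerate}
\item[(a)] $\Lambda$ is a continuous proper map of $\LL$ onto $\C$, and its fibers are connected. The coadjoint orbits of the loop group are the sets $\Lambda^{-1}(\C_d)$.
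\item[(b)] The set $\UU\subset\LL$ on which all $a^{(m)}_k$ are positive is dense in every orbit, and it is open in every orbit with regular $d$. There are functions $\zeta^{(m)}_k$ on $\UU$, with $|\zeta^{(m)}_k|^2=b^{(m)}_k$, such that $\Phi=(d,\zeta)$ is a homeomorphism of $\UU$ onto
$$
\Omega=\big\{(d,\zeta)\in\R^n\times h;\ \text{all the }a^{(m)}_k\text{ computed from }(d,|\zeta|^2)\text{ are positive}\big\}.
$$
\item[(c)] Each $\zeta^{(m)}_k$ is real-analytic near every point of $\UU$, and on $\UU$ we have
$$
\{\zeta^{(m)}_k,\zeta^{(l)}_q\}=0,\qquad \{\zeta^{(m)}_k,\bar\zeta^{(l)}_q\}=i\,\delta_{ml}\,\delta_{kq}.
$$
\end{enumerate}
\end{thm}

The motivation comes from two directions. The first is the search for integrable systems of Gelfand-Zeitlin type. Flaschka and Ratiu \cite{FR} found such a system on the Poisson-Lie group $U(n)^*$, and it is isomorphic to the classical one \cite{AM}. Alekseev and Davydenkova \cite{AD} recovered the same system, together with its inequalities, by tropicalizing the Poisson bracket of $U(n)^*$. Their method was extended to all compact groups in \cite{ABHL,AHLL}, and toric degenerations give another construction in that generality \cite{HK,HL}. These results concern finite-dimensional orbits. For affine Lie algebras, Gelfand-Zeitlin patterns are known on the side of representation theory \cite{Ti,FFNR}. Theorem~\ref{thm:main} provides the corresponding classical system. It concerns the Lie-Poisson bracket for loops in $U(n)$; we do not treat other compact groups, or the tropical limit of the dual Poisson-Lie group.

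The second direction is the Benjamin-Ono equation. For $n=1$ we have $a_k=1$, so that $\UU=\LL$ and $\Omega=\R\times h$. In this case $L_0$ is the Lax operator of the Benjamin-Ono equation, whose interlacing spectra were studied in \cite{NS,Mo}, and parts (b) and (c) are the theorem of G\'erard and Kappeler \cite{GK}. Our normalization of eigenvectors and our Lax equations are modelled on theirs. To our knowledge, Theorem~\ref{thm:main} is new for all $n\ge2$. The idea of the proof is to rebuild $U$ by bordering an infinite diagonal matrix $n$ times and then closing the chain by an isometry. This works for every point of $\C$, including those where eigenvalues collide.

The paper is organized in the following way. In Section~\ref{sec:cone} we derive trace formulas and identify the orbits. In Section~\ref{sec:inverse} we solve the inverse problem and finish the proof of part (a). In Section~\ref{sec:angles} we construct the coordinates $\zeta$ and compute their Poisson brackets. Section~\ref{sec:sbo} contains the application to the spin Benjamin-Ono equation. The facts about bordered operators used throughout are proved in Appendix~\ref{app}.

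\section{Toeplitz operators and interlacing inequalities}\label{sec:cone}

\subsection{Poisson bracket on loops}

We write $\int$ for the mean value over $x\in\R/2\pi\Z$, and $H^s$ for Sobolev spaces. The scalar product on $E=L^2(S^1,\CC^n)$ is $\langle f,g\rangle=\int g^*f$, and the one on $\LL$ is $\int\tr UV$. Let $\GG$ be the identity component of the loop group $H^1(S^1,U(n))$. Its coadjoint action at level one is
$$
g\cdot U=gUg^{-1}+ig'g^{-1},\qquad D+g\cdot U=g(D+U)g^{-1}.
$$
A Hermitian loop $M\in H^1$ generates the vector field
$$
V_M(U)=i[M,L]=i[M,U]-M'.
$$

We call a function on an open subset of $\LL$ \emph{admissible} if it is real-analytic and its gradient is a real-analytic map to $H^1$. An admissible function $F$ has a real-analytic Hamiltonian vector field $X_F=V_{\nabla F}$, and we put
$$
\{F,G\}=dG(X_F)=\int\tr\big(iU[\nabla G,\nabla F]+\nabla F\,(\nabla G)'\big).
$$
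The bracket is extended to complex-valued functions by linearity. The Jacobi identity holds in the form $X_F\{G,K\}+\text{cyclic}=0$: the terms with second derivatives cancel in pairs, and what remains is the Jacobi identity for the central extension of the Lie algebra of $H^1$ loops.

\subsection{The affine Gelfand-Zeitlin cone}

Let $E_m\subset E$ be the closed span of the vectors $e_l$ with $l\ge m$, and let $\Pi_m$ be the orthogonal projection onto $E_m$. Multiplication by $U$ is a compact operator $H^1\to L^2$. Hence $L_m=\Pi_mL|_{E_m}$ is self-adjoint on $E_m\cap H^1$, is bounded below, and has compact resolvent. Finite combinations of the $e_l$ form a core for it.

Let $S$ be multiplication by $e^{ix}$. Then $Se_m=e_{m+n}$ and $L_{m+n}S=S(L_m+1)$. With respect to the splitting $E_m=\CC e_m\oplus E_{m+1}$,
$$
L_m=\begin{pmatrix}c_m&v_m^*\\ v_m&L_{m+1}\end{pmatrix},\qquad c_m=\langle Le_m,e_m\rangle,\quad v_m=\Pi_{m+1}Le_m .
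$$
So $L_m$ is a bordering of $L_{m+1}$ in the sense of Appendix~\ref{app}, and \eqref{eq:gz} holds.

For any array which satisfies \eqref{eq:gz} and has summable $b$, the limits $d_j$ are finite, and
\begin{equation}\label{eq:lambda}
\la^{(j-k)}_k=d_j-\sum_{q\ge k}b^{(j-q-1)}_q .
\end{equation}
In particular,
\begin{equation}\label{eq:growth}
\la^{(m)}_k=(m+k)/n+O(1)
\end{equation}
uniformly in $m$ and $k$. With $j=m+k$, we also get
\begin{equation}\label{eq:a}
a^{(m)}_k=d_{j+1}-d_j+\sum_{q\ge k}\big(b^{(j-q-1)}_q-b^{(j-q)}_q\big).
\end{equation}
Thus, in the coordinates $(d,b)$, the polyhedron $\C_d$ is given by the inequalities $b\ge0$ and $a\ge0$, with $a$ defined by \eqref{eq:a}.

\begin{prop}\label{prop:trace}
For every $U\in\LL$ we have $\Lambda(U)\in\C$, and
\begin{equation}\label{eq:energy}
\int\tr U=\sum_{j=0}^{n-1}d_j,\qquad
\|U\|^2=\sum_{j=0}^{n-1}d_j^2+2\sum_{m=0}^{n-1}\sum_{k\ge0}\Big\lfloor\frac{m+k+1}{n}\Big\rfloor b^{(m)}_k .
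\end{equation}
\end{prop}

\begin{proof}
By Lemma~\ref{lem:border}, the series $\sum_k(1+|\la^{(m+1)}_k|)\,b^{(m)}_k$ converges for each $m$. So $b$ is summable, \eqref{eq:growth} applies, and $\Lambda(U)\in\C$.

The matrix of $U$ in the basis $e_l$ is Hermitian and $n$-periodic, and $De_m=0$ for $0\le m<n$. Therefore
$$
\int\tr U=\sum_{m=0}^{n-1}c_m,\qquad \|U\|^2=\sum_{m=0}^{n-1}\big(c_m^2+2\|v_m\|^2\big).
$$
The first identity in \eqref{eq:energy} follows from \eqref{eq:tr1} and \eqref{eq:lambda}. By \eqref{eq:tr2},
$$
\|U\|^2=\sum_{m=0}^{n-1}\Big((\la^{(m)}_0)^2+\sum_{k\ge0}\big((\la^{(m)}_{k+1})^2-(\la^{(m+1)}_k)^2\big)\Big).
$$
Write $m+k+1=pn+j$ with $0\le j<n$. By periodicity, the term with indices $(m,k)$ equals
$$
(\la^{(j-k-1)}_{k+1})^2-(\la^{(j-k)}_k)^2+2p\,b^{(m)}_k .
$$
For fixed $j$, the differences of squares telescope to $d_j^2-(\la^{(j)}_0)^2$.
\end{proof}

\begin{prop}\label{prop:proper}
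The map $\Lambda:\LL\to\C$ is continuous and proper.
\end{prop}

\begin{proof}
Suppose that $U_i$ converges weakly to $U$. Then $U_i\to U$ in $H^{-1}$, and hence in the norm of operators $H^1\to H^{-1}$, since $H^1$ is an algebra. The operators $L_m$ are uniformly bounded below and converge in the norm resolvent sense. So every $\la^{(m)}_k$ converges, and so does every $b^{(m)}_k$. By \eqref{eq:energy}, the sums $\sum(k+1)b^{(m)}_k$ stay bounded. Hence $b$ converges in $\ell^1$, and $d$ converges.

If $U_i\to U$ in norm, the sum of the nonnegative series in \eqref{eq:energy} converges as well. Together with termwise convergence, this gives convergence in $\C$.

Conversely, let $\Lambda(U_i)\to\la$ in $\C$. By \eqref{eq:energy} the sequence $U_i$ is bounded, so a subsequence has a weak limit $U$. By the first paragraph, $\Lambda(U)=\la$. Then \eqref{eq:energy} gives $\|U_i\|\to\|U\|$, and the subsequence converges in norm.
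\end{proof}

\begin{prop}\label{prop:orbits}
The numbers $d_j$, $j\in\Z$, are the eigenvalues of $L$, counted with multiplicity. The level sets of $d$ are the orbits of $\GG$.
\end{prop}

\begin{proof}
Choose $z$ with large imaginary part, so that the compact operator $K=U(D-z)^{-1}$ has norm less than one. As $m\to-\infty$,
$$
(L_m-z)^{-1}\Pi_m=(D-z)^{-1}\Pi_m(1+\Pi_mK\Pi_m)^{-1}\longrightarrow(L-z)^{-1}
$$
in norm. The eigenvalues of $L_m$ are $\la^{(m)}_{j-m}$, $j\ge m$. The $j$-th one tends to $d_j$, and by \eqref{eq:growth} only a fixed finite set of indices $j$ contributes to a given bounded interval. This proves the first claim.

The spectrum of $L$ determines the sequence $d_j$ up to a shift of the index, and each unit shift changes $d_0+\dots+d_{n-1}$ by one. Both the spectrum and $\int\tr U$ are $\GG$-invariant. By \eqref{eq:energy}, so is $d$.

By Floquet theory (see \cite[Section 4.3]{PS}), every orbit contains a constant loop $\mathrm{diag}(\delta_0,\dots,\delta_{n-1})$ with $\delta_0\le\dots\le\delta_{n-1}\le\delta_0+1$. For this loop $L$ is diagonal in the basis $e_l$, and $d=\delta$. Hence $d$ separates orbits.
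\end{proof}

\begin{example}
Let $U$ be a constant matrix whose spectrum lies in an interval of length less than one. For $0\le m<n$, the operator $L_m$ is the direct sum of the lower right corner of $U$ of size $n-m$ and the matrices $U+1,U+2,\dots$. The numbers $\la^{(m)}_k$ with $m\ge0$ and $m+k<n$ form the usual Gelfand-Zeitlin pattern of $U$, with top row $d$. For these $m$, we have $b^{(m)}_k=0$ whenever $m+k+1\ge n$.
\end{example}

\section{The inverse problem}\label{sec:inverse}

Fix $\la\in\C$, and let $\Delta_m$ be the diagonal operator on $\ell^2$ with eigenvalues $\la^{(m)}_k$. A \emph{gluing datum} for $\la$ is a collection of unitary maps
$$
W_m:\CC\oplus\ell^2\to\ell^2,\qquad 0\le m<n,
$$
such that $W_m^*\Delta_mW_m$ is a bordering of $\Delta_{m+1}$.

Suppose that $\Lambda(U)=\la$. Choose orthonormal eigenbases $f^{(m)}_k$ of the operators $L_m$ which are periodic, in the sense that $f^{(m+n)}_k=Sf^{(m)}_k$. Expanding the basis $e_m,f^{(m+1)}_0,f^{(m+1)}_1,\dots$ of $E_m$ in the basis $f^{(m)}_k$, we obtain a gluing datum.

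\begin{prop}\label{prop:glue}
Every gluing datum arises in this way from a unique $U\in\LL$.
\end{prop}

\begin{proof}
Let $J_m$ be the restriction of $W_m$ to $\ell^2$. In the space $\ell^2$, put
\begin{equation}\label{eq:model}
A=\Delta_0,\qquad S=J_0\cdots J_{n-1},\qquad e_{pn+j}=S^pJ_0\cdots J_{j-1}W_j(1),
\end{equation}
where $p\ge0$ and $0\le j<n$. If the datum comes from $U$, these are $L_0$, $S$ and $e_l$ written in the basis $f^{(0)}_k$. So the datum determines all matrix elements of $L_0$, and hence $U$.

We turn to existence. The operator $S$ is an isometry, and $e_0,\dots,e_{n-1}$ is an orthonormal basis of the orthogonal complement of its range. So the vectors $e_l$, $l\ge0$, are orthonormal. They lie in $\Dom A$, and
$$
S(\Dom A)=\Dom A\cap S\ell^2,\qquad S^*AS=\Delta_n=A+1 .
$$
It follows that the Hermitian matrix $\langle Ae_m,e_l\rangle-\lfloor m/n\rfloor\delta_{lm}$ is invariant under $(l,m)\mapsto(l+n,m+n)$. Its columns are square summable by Bessel's inequality. Hence there is $U\in\LL$ such that $A$ and $L_0$ have the same matrix elements.

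The main point is that the vectors $e_l$ are complete. This is equivalent to $S^{*p}f\to0$ for all $f$, and it is enough to consider unit vectors $f\in\Dom A$. Put $f_p=S^{*p}f$. Then
$$
f_p=Sf_{p+1}+r_p,\qquad r_p\in\mathrm{span}(e_0,\dots,e_{n-1}),\qquad \sum_p\|r_p\|^2\le1,
$$
and all $f_p$ lie in $\Dom A$. Let $Q(g)=\langle Ag,g\rangle$. Since $A$ is bounded on the span of $e_0,\dots,e_{n-1}$, we have $Q(Sf_{p+1})\le Q(f_p)+C\|r_p\|$, with $C$ independent of $p$. On the other hand, $Q(Sf_{p+1})=Q(f_{p+1})+\|f_{p+1}\|^2$. We sum over $p<P$, and use the fact that $A$ is bounded below:
$$
P\,\|f_P\|^2\le\sum_{p=1}^P\|f_p\|^2\le Q(f)-Q(f_P)+C\sqrt P=O(\sqrt P).
$$
Thus $f_P\to0$.

We can now identify $\ell^2$ with $E_0$ by means of the basis $e_l$. The self-adjoint operators $A$ and $L_0$ agree on a core for $L_0$, so they are equal. For $0\le m\le n$, the isometry $J_0\cdots J_{m-1}$ identifies $\Delta_m$ with $L_m$. Therefore $\Lambda(U)=\la$, and the images of the standard basis of $\ell^2$ are periodic eigenbases which produce the given datum.
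\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
In view of Propositions \ref{prop:trace}--\ref{prop:orbits}, it remains to show that each fiber is nonempty and connected. By \eqref{eq:growth}, consecutive rows of $\la\in\C$ satisfy the hypothesis of Lemma~\ref{lem:border}(ii). So a gluing datum $(W_m)$ exists, and the fiber is nonempty by Proposition~\ref{prop:glue}.

Let $\Gamma_m$ be the group of unitary operators commuting with $\Delta_m$, in the strong topology. It is a product of finite-dimensional unitary groups, so it is compact and connected. By Lemma~\ref{lem:border}(ii), the gluing data for $\la$ are exactly the collections
$$
\gamma_mW_m(1\oplus\gamma'_m),\qquad \gamma_m\in\Gamma_m,\quad\gamma_m'\in\Gamma_{m+1}.
$$
The vectors $e_l$ in \eqref{eq:model} depend continuously on $\gamma$ and $\gamma'$. So does the vector $Ae_0$ and, more generally, the border vector $v_m$ for $0\le m<n$. Hence each Fourier coefficient of $U$ is continuous in $(\gamma,\gamma')$. The norm of $U$ is constant by \eqref{eq:energy}, so $U$ itself is continuous in $(\gamma,\gamma')$. The fiber is thus a continuous image of a connected group.
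\end{proof}

\begin{prop}\label{prop:dense}
The loops for which all inequalities \eqref{eq:gz} are strict are dense in every orbit.
\end{prop}

\begin{proof}
Given $d$, choose $C$ so large that the periodic sequence $\eta_j=C+\frac12(d_j-j/n)$ is positive, and put $\la^{(j-k)}_k=d_j-2^{-k}\eta_j$. All $b^{(m)}_k$ are positive. All $a^{(m)}_k$ are positive too, because $\eta_{j+1}-\eta_j=\frac12(d_{j+1}-d_j)-\frac1{2n}$. By part (a), the orbit contains a point $U_1$ with this array.

Any other point $U_0$ of the orbit is joined to $U_1$ by a real-analytic path $U_t=e^{itM_1}\cdots e^{itM_p}\cdot U_0$. Along this path, the eigenvalues of each $L_m$ can be arranged into real-analytic functions of $t$ \cite[Theorem VII.3.9]{Ka}. At $t=1$ the spectra of $L_m$ and $L_{m+1}$ are disjoint. Hence they are disjoint for all but countably many $t$.
\end{proof}

\begin{rem}
On each $\C_d$, the diagonal entries $c_m$ and the energy $\|U\|^2$ are affine functions, by \eqref{eq:tr1} and \eqref{eq:energy}. So the moment map for the constant diagonal loops and the rotation of the circle factors through an affine projection of $\C_d$. This gives a convexity theorem of Atiyah-Pressley type \cite{AP}, with connected fibers, just as the finite system gives the Schur-Horn theorem.
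\end{rem}

\section{Action-angle variables}\label{sec:angles}

\subsection{Coordinates}

Let $U\in\UU$. By Lemma~\ref{lem:strict}, all eigenvalues of all $L_m$ are simple, and
$$
\langle f^{(m)}_0,e_m\rangle\ne0,\qquad \langle f^{(m)}_{k+1},f^{(m+1)}_k\rangle\ne0 .
$$
There is a unique choice of unit eigenvectors for which all these numbers are positive. We call it \emph{normalized}; it is periodic. Explicitly, if $P^{(m)}_k$ are the spectral projections, then the normalized $f^{(m)}_k$ is a positive multiple of
\begin{equation}\label{eq:proj}
P^{(m)}_kP^{(m+1)}_{k-1}\cdots P^{(m+k)}_0e_{m+k}.
\end{equation}
Lemma~\ref{lem:strict} also gives positive numbers $\kappa^{(m)}_k$, depending only on $\Lambda(U)$, such that $|\langle Le_m,f^{(m+1)}_k\rangle|^2=\kappa^{(m)}_kb^{(m)}_k$. Using the normalized eigenvectors, we define
$$
\zeta^{(m)}_k=(\kappa^{(m)}_k)^{-1/2}\,\langle Le_m,f^{(m+1)}_k\rangle .
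$$
For arbitrary unit eigenvectors, and with $j=m+k+1$, this reads
\begin{equation}\label{eq:zeta}
\zeta^{(m)}_k=\frac{\langle Le_m,f^{(m+1)}_k\rangle}{(\kappa^{(m)}_k)^{1/2}}\,\frac{w}{|w|},\qquad
w=\langle f^{(j)}_0,e_j\rangle\prod_{q=0}^{k-1}\langle f^{(j-q-1)}_{q+1},f^{(j-q)}_q\rangle .
\end{equation}

Each $\zeta^{(m)}_k$ extends to an admissible function on a neighborhood of $U$ in $\LL$. Indeed, by \eqref{eq:proj} and \eqref{eq:kappa}, it is an analytic expression in finitely many contour integrals of matrix elements of products of resolvents $R=(L_l-z)^{-1}\Pi_l$, taken between the vectors $e_l$ and $Le_l$. A resolvent is analytic in $U$ as an operator $L^2\to H^1$, and its derivative in the direction $V$ is $-RVR$. So the differential of such a matrix element is a finite sum of terms $\langle Vf,g\rangle=\int\tr(Vfg^*)$ with $f,g\in H^1$. The same reasoning shows that a simple eigenvalue is admissible.

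\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Density follows from Proposition~\ref{prop:dense}. If $d$ is regular, then by \eqref{eq:a} the numbers $a^{(m)}_k$ with large $k$ are bounded away from zero, and they depend continuously on $(d,b)$, uniformly in $m$ and $k$. So the set
$$
\UU_\reg=\{U\in\UU;\ d\text{ is regular}\}
$$
is open in $\LL$.

A point $(d,\zeta)\in\Omega$ defines an array $\la\in\C$ with $b=|\zeta|^2$. For each $m$, border $\Delta_{m+1}$ by the number $c_m$ given by \eqref{eq:tr1} and the vector with components $(\kappa^{(m)}_k)^{1/2}\zeta^{(m)}_k$. By Lemmas \ref{lem:border} and \ref{lem:strict}, the result has eigenvalues $\la^{(m)}_k$. It has a unique eigenbasis with the two positivity properties above, and this eigenbasis defines $W_m$. Conversely, if $\Phi(U)=(d,\zeta)$, then the normalized eigenvectors of $U$ produce exactly this gluing datum. By Proposition~\ref{prop:glue}, $\Phi:\UU\to\Omega$ is a bijection.

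The components of $\Phi$ are continuous, and so is the norm of $\zeta$ in $h$, by Proposition~\ref{prop:proper}. Hence $\Phi$ is continuous. If $\Phi(U_i)\to\Phi(U)$, then $\Lambda(U_i)\to\Lambda(U)$. By properness, every subsequence of $U_i$ has a limit point $U'$. It has the same array as $U$, so it lies in $\UU$, and $\Phi(U')=\Phi(U)$. Thus $U'=U$, and $\Phi^{-1}$ is continuous.
\end{proof}

Taking convex combinations with a strict array with regular $d$, and keeping the phases of $\zeta$ fixed, we see that the points of $\UU_\reg$ with all $b^{(m)}_k>0$ are dense in $\UU$.

\subsection{Poisson brackets}

\begin{prop}\label{prop:lax}
Two eigenvalues $\la^{(m)}_k$ and $\la^{(l)}_q$ Poisson commute wherever both are simple. On $\UU_\reg$,
$$
\{\la^{(m)}_k,\zeta^{(l)}_q\}=
\begin{cases}
i\,\zeta^{(l)}_q&\text{if }q\ge k\text{ and }l+q+1\equiv m+k\pmod n,\\
0&\text{otherwise.}
\end{cases}
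$$
\end{prop}

\begin{proof}
Put $f=f^{(m)}_k$. The gradient of $\la^{(m)}_k$ is the loop $M(x)=f(x)f(x)^*$. Expanding the scalar function $f^*g$ in a Fourier series, we get
$$
Mg=\sum_{p\in\Z}\langle g,S^pf\rangle\,S^pf=\sum_{m'\equiv m}P^{(m')}_kg .
$$
For $g\in H^1$, this series and each of its two tails converge in $H^1$. Let
$$
N_l=\sum_{m'\equiv m,\ m'>l}P^{(m')}_k .
$$
This operator is self-adjoint, it preserves $H^1$, its range lies in $E_{l+1}$, and $N_le_l=0$.

If $m'\le l$, then $E_l\subset E_{m'}$, and $P^{(m')}_k$ commutes with $L_{m'}$. So the compression of $[P^{(m')}_k,L]$ to $E_l$ vanishes. Denoting by a dot the derivative along the Hamiltonian vector field $V_M=i[M,L]$, we obtain the Lax equations
\begin{equation}\label{eq:lax}
\dot L_l=i[N_l,L_l],\qquad l\in\Z .
\end{equation}
They imply that every simple eigenvalue has derivative zero.

On $\UU_\reg$ the flow therefore preserves the whole array, and with it the numbers $\kappa$. Formula \eqref{eq:zeta} does not depend on the phases of the eigenvectors, so by \eqref{eq:lax} we may differentiate it assuming $\dot f^{(l)}_q=iN_lf^{(l)}_q$. Let $\varepsilon^{(l)}_q=1$ if $l\equiv m$ and $q=k$, and $\varepsilon^{(l)}_q=0$ otherwise. Then $(N_l-N_{l+1})f^{(l+1)}_q=\varepsilon^{(l+1)}_qf^{(l+1)}_q$. Using also $N_le_l=0$, we find
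\begin{align*}
\langle f^{(l)}_0,e_l\rangle^{\textstyle\cdot}&=0,\\
\langle f^{(l)}_{q+1},f^{(l+1)}_q\rangle^{\textstyle\cdot}&=i\varepsilon^{(l+1)}_q\,\langle f^{(l)}_{q+1},f^{(l+1)}_q\rangle,\\
\langle L_le_l,f^{(l+1)}_q\rangle^{\textstyle\cdot}&=i\varepsilon^{(l+1)}_q\,\langle L_le_l,f^{(l+1)}_q\rangle .
\end{align*}
Substituting in \eqref{eq:zeta} gives $\dot\zeta^{(l)}_q=i\sum_{s\le q}\varepsilon^{(l+q+1-s)}_s\,\zeta^{(l)}_q$, which is the stated formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(c)]
We use Greek letters for pairs $(m,k)\in\Z/n\times\Z_{\ge0}$. Since $b^{(m)}_k=\la^{(m)}_{k+1}-\la^{(m+1)}_k$, Proposition~\ref{prop:lax} gives
\begin{equation}\label{eq:bzeta}
\{b_\alpha,b_\beta\}=0,\qquad\{b_\alpha,\zeta_\beta\}=-i\,\delta_{\alpha\beta}\,\zeta_\beta
\end{equation}
on $\UU_\reg$. In the coordinates $\Phi$, the flow of $b_\alpha$ rotates $\zeta_\alpha$ and fixes everything else. In particular, it is complete and $2\pi$-periodic.

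Where $b_\alpha b_\beta>0$, the angles $\varphi_\alpha=\arg\zeta_\alpha$ and $\varphi_\beta=\arg\zeta_\beta$ are locally admissible, and $\{b_\gamma,\varphi_\alpha\}=-\delta_{\gamma\alpha}$. By the Jacobi identity, $\{\varphi_\alpha,\varphi_\beta\}$ is invariant under the flows of all $b_\gamma$. The orbit of a point under finite products of these flows is dense in its fiber of $\Lambda$. So $\{\varphi_\alpha,\varphi_\beta\}$ is constant on each fiber.

To evaluate it, consider the orthogonal involution $(\tau U)(x)=\overline{U(-x)}$. It conjugates the matrix elements of $L$ in the basis $e_l$. Hence it preserves $\Lambda$ and replaces $\zeta$ by $\bar\zeta$. It reverses the sign of the bracket, because $V_{\tau M}(\tau U)=-\tau V_M(U)$. Each fiber in $\UU_\reg$ contains a point with all $\zeta_\gamma\ge0$, and this point is fixed by $\tau$, since $\Phi$ is injective. At this point
$$
\{\varphi_\alpha,\varphi_\beta\}=-\{-\varphi_\alpha,-\varphi_\beta\},
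$$
so the bracket vanishes.

The relations obtained for $b$ and $\varphi$ are equivalent to the stated relations for $\zeta=\sqrt b\,e^{i\varphi}$. They hold on a dense subset of $\UU$, and hence on all of $\UU$ by continuity.
\end{proof}

\begin{rem}
Let $d$ be regular and $\delta=\min_j(d_{j+1}-d_j)$. By \eqref{eq:a}, the set $\Omega$ contains all $(d,\zeta)$ with $\sum|\zeta_\alpha|^2<\delta$. The flows of $\mathrm{Re}\,\zeta_\alpha$ and $\mathrm{Im}\,\zeta_\alpha$ are smooth, and in the coordinates $\Phi$ they are translations. So on each finite-dimensional coordinate subspace, $\Phi^{-1}$ is a smooth symplectic embedding into the orbit. In particular, the orbit contains symplectic balls of capacity $2\pi\delta$ of every dimension. For $n\ge2$, this is the area of the smallest of the spheres on which a single $b^{(m)}_0$ varies in $[0,d_{m+1}-d_m]$ and all other $b$ vanish. It is the affine analogue of the lower bound for the Gromov width of coadjoint orbits (see \cite{AHLL}).
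\end{rem}

\begin{rem}
Let $\ell$ be a positive integer with $\ell d\in\Z^n$. The Bohr-Sommerfeld points of $\C_d$ at level $\ell$ are those where all $\ell b_\alpha$ are integers. At such a point, the sequences $k\mapsto\ell(d_j-\la^{(j-k)}_k)$ are partitions which together form a cylindric plane partition. These objects label a basis of the corresponding integrable $\widehat{\mathfrak{gl}}_n$-module of level $\ell$ \cite{Ti,FFNR}. So the relation between lattice points and representations found in \cite{GS} persists for loop groups.
\end{rem}

\section{The spin Benjamin-Ono equation}\label{sec:sbo}

The Hamiltonian
$$
\HH(U)=\int\tr\Big(\frac12\,U|D|U+\frac13\,U^3\Big)
$$
generates the equation
\begin{equation}\label{eq:sbo}
\partial_tU+\partial_x\big(|D|U+U^2\big)=i\,[\,|D|U,U\,].
\end{equation}
Up to the signs of $U$ and $t$, this is the spin Benjamin-Ono equation of Berntson, Langmann and Lenells \cite{BLL}. G\'erard \cite{G1} found its Lax pair and proved that it is globally well-posed in $H^s$ for all integers $s\ge2$. For $\la\in\C$, define
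$$
\omega^{(m)}_k=\sum_{\substack{0\le q\le k\\ q\equiv m+k+1\ (\mathrm{mod}\ n)}}\big(2\la^{(0)}_q+1\big).
$$

\begin{thm}\label{thm:sbo}
The flow of \eqref{eq:sbo} on $H^2$ extends to a continuous flow on $\LL$. It preserves $\Lambda$, and all its trajectories are almost periodic. On $\UU$ it is given by
\begin{equation}\label{eq:linear}
d(t)=d(0),\qquad\zeta_\alpha(t)=e^{-i\omega_\alpha t}\,\zeta_\alpha(0).
\end{equation}
\end{thm}

\begin{proof}
We first express $\HH$ through the actions. Let $U\in H^1$. Write $\int\tr U^3$ as a sum over triples of indices modulo the period, and sort the triples by their smallest index. Since also $\sum_{m=0}^{n-1}\langle Dv_m,v_m\rangle=\frac12\int\tr U|D|U$, we get
$$
3\HH=\sum_{m=0}^{n-1}\big(c_m^3+3c_m\|v_m\|^2+3\langle Lv_m,v_m\rangle\big).
$$
By \eqref{eq:tr3},
$$
3\HH=\sum_{m=0}^{n-1}\Big((\la^{(m)}_0)^3+\sum_{k\ge0}\big((\la^{(m)}_{k+1})^3-(\la^{(m+1)}_k)^3\big)\Big).
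$$
Changing one $b_\alpha$ at fixed $d$ changes finitely many eigenvalues in each period, according to \eqref{eq:lambda}. The contributions of the rows $1,\dots,n-1$ cancel, and $\la^{(0)}_q$ enters through $(\la^{(0)}_q)^3-(\la^{(0)}_q+1)^3$. Hence $\partial\HH/\partial b_\alpha=\omega_\alpha$.

On $H^1\cap\UU_\reg$, the resolvents map $H^1$ to $H^2$. So the Hamiltonian vector fields of the eigenvalues, of $\mathrm{Re}\,\zeta_\alpha$ and of $\mathrm{Im}\,\zeta_\alpha$ are smooth vector fields in the $H^1$ topology. The flows of the eigenvalues preserve the array. The flows of $\mathrm{Re}\,\zeta_\alpha$ and $\mathrm{Im}\,\zeta_\alpha$ preserve $d$ and all $b_\beta$ with $\beta\ne\alpha$. Differentiating $\HH$ along them and using \eqref{eq:bzeta}, we obtain at smooth points
$$
\{\HH,\la^{(m)}_k\}=0,\qquad\{\HH,\zeta_\alpha\}=\omega_\alpha\{b_\alpha,\zeta_\alpha\}=-i\omega_\alpha\zeta_\alpha .
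$$
So smooth solutions starting in $\UU_\reg$ stay there and satisfy \eqref{eq:linear}.

Now let $U\in\LL$ be arbitrary, and choose a gluing datum for it. Let $U(t)$ be the loop obtained by replacing $W_{n-1}$ with $W_{n-1}(1\oplus e^{it(2\Delta_0+1)})$. Then $\Lambda(U(t))=\Lambda(U)$. In \eqref{eq:model}, the only change is that $S$ becomes $Se^{it(2L_0+1)}$. So for $0\le m,j<n$ and $p\ge0$,
\begin{equation}\label{eq:explicit}
\langle U(t)e_m,e_{pn+j}\rangle=\big\langle Ue_m,\big(Se^{it(2L_0+1)}\big)^pe_j\big\rangle .
\end{equation}
The right hand side is continuous in $(t,U)$, and $\|U(t)\|=\|U\|$ by \eqref{eq:energy}. Hence $U(t)$ is continuous in $(t,U)$. A trajectory is the image of a one-parameter subgroup of the compact group $\Gamma_0=\Gamma_n$ under the continuous map considered in the proof of Theorem~\ref{thm:main}(a). Therefore it is almost periodic.

For $U\in\UU$, the change of the gluing datum multiplies $\langle f^{(l)}_{q+1},f^{(l+1)}_q\rangle$ and $\langle Le_l,f^{(l+1)}_q\rangle$ by $\exp(-it(2\la^{(0)}_q+1))$ if $l+1\equiv0$. It leaves the other factors in \eqref{eq:zeta} unchanged. This gives \eqref{eq:linear}. In particular, $U(t)$ solves \eqref{eq:sbo} for smooth $U\in\UU_\reg$.

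It remains to see that such $U$ are dense in $H^2$. Near any point of $\LL$, each of the countably many conditions $a^{(m)}_k=0$ and $d_j=d_{j+1}$ implies the vanishing of a real-analytic function. This function is a resultant or a discriminant of characteristic polynomials of finite spectral parts of $L_m$, $L_{m+1}$ or $L$. It is not identically zero, because loops with strict arrays and regular $d$ are dense in $\LL$. So its zero set is nowhere dense in $H^2$. By Baire's theorem, the open set $H^2\cap\UU_\reg$ is dense in $H^2$, and so are its smooth elements. Thus $U(t)$ agrees with the flow on $H^2$, and the group law extends to $\LL$ by continuity.
\end{proof}

\begin{rem}
Formula \eqref{eq:explicit} is the matrix form of G\'erard's explicit formula for the Benjamin-Ono equation \cite{G2}. Formulas of this type were used by G\'erard and Lenzmann for the half-wave maps equation \cite{GL}.
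\end{rem}

\appendix

\section{Bordered operators}\label{app}

Let $B$ be a self-adjoint operator on an infinite-dimensional Hilbert space $K$. Assume that it is bounded below and has compact resolvent, with eigenvalues $\mu_0\le\mu_1\le\dots$. A \emph{bordering} of $B$ is an operator
$$
A=\begin{pmatrix}c&v^*\\ v&B\end{pmatrix},\qquad c\in\R,\quad v\in K,
$$
on $\CC e\oplus K$, with domain $\CC e\oplus\Dom B$. By the min-max principle, its eigenvalues satisfy $\la_k\le\mu_k\le\la_{k+1}$. Put $b_k=\la_{k+1}-\mu_k$ and
$$
F(z)=c-z-\langle(B-z)^{-1}v,v\rangle .
$$
The next lemma is a form of the Markov-Krein correspondence (see \cite{Ke}). We include the proof, since we need the exact summability condition.

\begin{lem}\label{lem:border}
(i) The series $\sum(1+|\mu_k|)b_k$ converges, and
\begin{align}
F(z)&=(\la_0-z)\prod_{k\ge0}\frac{\la_{k+1}-z}{\mu_k-z},\label{eq:prod}\\
c&=\la_0+\sum_k(\la_{k+1}-\mu_k),\label{eq:tr1}\\
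c^2+2\|v\|^2&=\la_0^2+\sum_k(\la_{k+1}^2-\mu_k^2).\label{eq:tr2}
\end{align}
If $v\in\Dom B$, then also
\begin{equation}\label{eq:tr3}
c^3+3c\|v\|^2+3\langle Bv,v\rangle=\la_0^3+\sum_k(\la_{k+1}^3-\mu_k^3).
\end{equation}
(ii) Let $\la_k\le\mu_k\le\la_{k+1}$ be any interlacing sequence with $\sum(1+|\mu_k|)b_k<\infty$. Then it is the spectrum of a bordering of $B$. The number $c$ is unique, and the possible vectors $v$ form one orbit of the group of unitary operators commuting with $B$.
\end{lem}

\begin{proof}
Adding a constant, we may assume that all eigenvalues involved are positive. If $v$ is a finite combination of eigenvectors of $B$, then $b_k=0$ for large $k$. In this case the formulas are identities for a finite matrix: $F$ is a ratio of two characteristic polynomials, and the other three compare traces of powers.

Approximate a general $v$ in norm by such vectors. The eigenvalues converge. By \eqref{eq:tr2} for the approximations, the sums $\sum\mu_kb_k$ stay bounded. So the limiting series converges, and since $\mu_k\to\infty$, the tails of $\sum b_k$ are uniformly small. We can therefore pass to the limit in \eqref{eq:prod}. At $z=-s$ it reads
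$$
\log\frac{F(-s)}{s}=\log\Big(1+\frac{\la_0}{s}\Big)+\sum_k\int_{\mu_k}^{\la_{k+1}}\frac{dy}{y+s}.
$$
As $s\to+\infty$, we have $F(-s)/s=1+c/s-\|v\|^2/s^2+o(s^{-2})$. If $v\in\Dom B$, the remainder is $\langle Bv,v\rangle/s^3+o(s^{-3})$. Comparing the coefficients one after another, by monotone convergence, gives \eqref{eq:tr1}--\eqref{eq:tr3}.

For (ii), let $\rho$ be the spectral measure of $B$ at the vector $v$. The function $F$ and the pair $(c,\rho)$ determine each other, and $\rho$ determines $v$ up to a unitary operator commuting with $B$. By \eqref{eq:prod}, $F$ and the sequence $\la$ also determine each other, once $\mu$ is given. This proves the uniqueness statement.

For existence, replace $\la_{k+1}$ by $\mu_k$ for all $k\ge N$. The product \eqref{eq:prod} becomes a rational function with interlacing zeros and poles. So it has the form $c_N-z-\int(y-z)^{-1}d\rho_N(y)$, where $\rho_N$ is a positive measure supported on finitely many $\mu_k$. By \eqref{eq:tr1} and \eqref{eq:tr2}, the numbers $c_N$ and the masses of $\rho_N$ are bounded. Along a subsequence, $c_N$ converges to some $c$, and $\rho_N$ converges at each atom to a finite measure $\rho$. Any $v$ with spectral measure $\rho$ gives a bordering whose function $F$ is the required infinite product.
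\end{proof}

\begin{lem}\label{lem:strict}
Assume that $\la_k<\mu_k$ for all $k$. Then $A$ and $B$ have simple spectra. Their unit eigenvectors $f_k$ and $g_k$ satisfy
$$
\langle f_0,e\rangle\ne0,\qquad\langle f_{k+1},g_k\rangle\ne0,\qquad|\langle v,g_k\rangle|^2=\kappa_kb_k,
$$
where
\begin{equation}\label{eq:kappa}
\kappa_k=(\mu_k-\la_0)\prod_{l\ne k}\frac{\la_{l+1}-\mu_k}{\mu_l-\mu_k}=-\frac1{2\pi i}\oint\frac{F(z)\,dz}{z-\la_{k+1}}>0 .
\end{equation}
The integral is taken over a small circle around $\mu_k$ which does not pass through $\la_{k+1}$.
\end{lem}

\begin{proof}
Simplicity follows from $\la_k<\mu_k\le\la_{k+1}$. The formulas for $|\langle v,g_k\rangle|^2$ and for the integral are obtained by taking residues at $\mu_k$ in \eqref{eq:prod}. Every factor of the product in \eqref{eq:kappa} is positive.

An eigenvector of $A$ orthogonal to $e$ is an eigenvector of $B$ with the same eigenvalue. Since $\la_0<\mu_0$, this gives $\langle f_0,e\rangle\ne0$.

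If $b_k=0$, then $\langle v,g_k\rangle=0$. So $g_k$ is an eigenvector of $A$ with eigenvalue $\la_{k+1}$, and it is proportional to $f_{k+1}$. If $b_k>0$, then $\la_{k+1}$ is not an eigenvalue of $B$, and
$$
b_k\langle f_{k+1},g_k\rangle=\langle f_{k+1},e\rangle\,\langle v,g_k\rangle\ne0 .\qedhere
$$
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABHL} A. Alekseev, A. Berenstein, B. Hoffman, Y. Li, Poisson structures and potentials, in \emph{Lie Groups, Geometry, and Representation Theory}, Progr. Math. 326, Birkh\"auser, 2018.

\bibitem{AD} A. Alekseev, I. Davydenkova, Inequalities from Poisson brackets, \emph{Indag. Math.} 25 (2014).

\bibitem{AHLL} A. Alekseev, B. Hoffman, J. Lane, Y. Li, Action-angle coordinates on coadjoint orbits and multiplicity free spaces from partial tropicalization, arXiv:2003.13621.

\bibitem{AM} A. Alekseev, E. Meinrenken, Ginzburg-Weinstein via Gelfand-Zeitlin, \emph{J. Differential Geom.} 76 (2007).

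\bibitem{AP} M. Atiyah, A. Pressley, Convexity and loop groups, in \emph{Arithmetic and Geometry II}, Progr. Math. 36, Birkh\"auser, 1983.

\bibitem{BLL} B. Berntson, E. Langmann, J. Lenells, Spin generalizations of the Benjamin-Ono equation, \emph{Lett. Math. Phys.} 112 (2022).

\bibitem{FFNR} B. Feigin, M. Finkelberg, A. Negut, L. Rybnikov, Yangians and cohomology rings of Laumon spaces, \emph{Selecta Math.} 17 (2011).

\bibitem{FR} H. Flaschka, T. Ratiu, A convexity theorem for Poisson actions of compact Lie groups, \emph{Ann. Sci. \'Ecole Norm. Sup.} 29 (1996).

\bibitem{G1} P. G\'erard, The Lax pair structure for the spin Benjamin-Ono equation, \emph{Adv. Contin. Discrete Models} (2023).

\bibitem{G2} P. G\'erard, An explicit formula for the Benjamin-Ono equation, \emph{Tunisian J. Math.} 5 (2023).

\bibitem{GK} P. G\'erard, T. Kappeler, On the integrability of the Benjamin-Ono equation on the torus, \emph{Comm. Pure Appl. Math.} 74 (2021).

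\bibitem{GL} P. G\'erard, E. Lenzmann, Global well-posedness and soliton resolution for the half-wave maps equation with rational data, preprint, 2024.

\bibitem{GS} V. Guillemin, S. Sternberg, The Gelfand-Cetlin system and quantization of the complex flag manifolds, \emph{J. Funct. Anal.} 52 (1983).

\bibitem{HK} M. Harada, K. Kaveh, Integrable systems, toric degenerations and Okounkov bodies, \emph{Invent. Math.} 202 (2015).

\bibitem{HL} B. Hoffman, J. Lane, Stratified gradient Hamiltonian vector fields and collective integrable systems, preprint, 2020.

\bibitem{Ka} T. Kato, \emph{Perturbation Theory for Linear Operators}, 2nd ed., Springer, 1976.

\bibitem{Ke} S. Kerov, Interlacing measures, in \emph{Kirillov's Seminar on Representation Theory}, Amer. Math. Soc. Transl. Ser. 2, 181, 1998.

\bibitem{Mo} A. Moll, Finite gap conditions and small dispersion asymptotics for the classical periodic Benjamin-Ono equation, \emph{Quart. Appl. Math.} 78 (2020).

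\bibitem{NS} M. Nazarov, E. Sklyanin, Integrable hierarchy of the quantum Benjamin-Ono equation, \emph{SIGMA} 9 (2013).

\bibitem{PS} A. Pressley, G. Segal, \emph{Loop Groups}, Oxford University Press, 1986.

\bibitem{Ti} P. Tingley, Three combinatorial models for $\widehat{\mathfrak{sl}}_n$ crystals, with applications to cylindric plane partitions, \emph{Int. Math. Res. Not.} (2008).

\end{thebibliography}

\end{document}
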